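\documentclass{amsbook}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\len}{\operatorname{len}}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}

\begin{document}
\frontmatter
\title{Polynomial-time simulation of stochastic differential equations with non-globally Lipschitz continuous coefficients and degenerate noise}
\author{Claude}
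\date{Autonomous unpublished manuscript}

\begin{abstract}
Error bounds for stochastic differential equations (SDEs) usually depend exponentially on a Lipschitz constant. For superlinearly growing coefficients they therefore give convergence, but often no useful bound on the cost. We show that an SDE with analytic or Gevrey coefficients can be simulated to accuracy $\varepsilon$ at a cost which is jointly polynomial in $\log(1/\varepsilon)$, in the dimensions of the state and of the noise, in the time horizon, and in the size of the coefficients on a region where the solution is likely to stay. No monotonicity, commutativity, ellipticity or H\"ormander condition is imposed, and only point values of the coefficients are used. The proof rests on a dimension-free moment bound for the logarithmic derivative of an increasing polynomial in iterated Brownian integrals. We apply the result to stochastic oscillators, Lorenz and Lotka--Volterra systems, Galerkin fluid models and molecular dynamics.
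\end{abstract}

\maketitle
\tableofcontents
\mainmatter

\chapter{Introduction}

We study how much work is needed to simulate a nonlinear stochastic differential equation (SDE). Our setting is as follows. Let $d,m,M\in\N$ and $0<T_1<\dots<T_M=T$, let $W$ be an $m$-dimensional standard Brownian motion, let $D\subset\R^d$ be open, let $\mu,\sigma_1,\dots,\sigma_m\colon D\to\R^d$ be smooth, and let $X$ be a $D$-valued solution of
\begin{equation}\label{eq:SDE}
X_t=x_0+\int_0^t\mu(X_u)\,du+\sum_{j=1}^m\int_0^t\sigma_j(X_u)\,dW^j_u,\qquad t\in[0,T].
\end{equation}
We impose only a local condition on the coefficients. Let $K\ni x_0$ be a closed subset of $\R^d$ and let $s\ge1$ and $L\ge2$ be such that every $x$ with $\dist(x,K)<1/L$ lies in $D$ and satisfies
\begin{equation}\label{eq:gevrey}
\|\mu^{(i)}(x)\|+\sum_{j=1}^m\|\sigma_j^{(i)}(x)\|\le L^{i+1}(i!)^s\qquad\text{for all }i\ge0 .
\end{equation}
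The case $s=1$ is that of analytic coefficients. For polynomial coefficients and a ball $K$, the number $L$ grows like a power of the radius.

Euler's method can diverge strongly when the coefficients grow superlinearly \cite{HJK}. Hutzenthaler \& Jentzen \cite{HJ} proved that an increment-tamed Euler method converges strongly under a Lyapunov condition and polynomial growth. Their theorem covers many models from applications, but it gives no rate and hence no bound on the cost. They later obtained rates under exponential integrability conditions \cite{HJ20}. In general, Euler's method need not have any strong or weak rate (Hairer, Hutzenthaler \& Jentzen \cite{HHJ}). There are also smooth SDEs which no method based on fixed observations of $W$ approximates at a polynomial rate (Jentzen, M\"uller-Gronbach \& Yaroslavtseva \cite{JMY}; see also the survey \cite{MY}). Even for linear coefficients, equidistant observations of $W$ allow only the order $1/2$ (Clark \& Cameron \cite{CC}).

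A Monte Carlo computation, however, generates its own noise. It only needs an output which is close to $X$ under some coupling. Davie \cite{DavieKMT,DavieC} used this freedom to obtain higher orders under nondegeneracy conditions, and order one without them; see also Theorem~1.1 in Flint \& Lyons \cite{FL}. Costs that are at most polylogarithmic in the accuracy are known when the noise has additional structure. Blanchet, Jin \& Liu \cite{BJL}, improving on Blanchet \& Zhang \cite{BZ}, simulate uniformly elliptic SDEs with bounded $C^1$ coefficients exactly, at a finite expected cost for each fixed dimension. Chen, Chewi, Rakhlin \& Zhang \cite{CCRZ} obtain high accuracy with a mild dependence on the dimension for Langevin equations, by means of Girsanov's theorem. These methods use density ratios with respect to a tractable process, which a general degenerate SDE does not provide. For polynomial ordinary differential equations in a fixed dimension, a cost polynomial in the number of digits is known (Pouly \& Gra\c{c}a \cite{PG}).

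Our main result gives such a bound for the SDE~\eqref{eq:SDE}, uniformly in the dimension. An \emph{operation} is an arithmetic operation, a comparison or an elementary function of real numbers, a draw of a uniform or Gaussian variable, or an evaluation of $\mu$ and $\sigma$ at a point of $\R^d$. Evaluations outside $D$ return zero.

\begin{theorem}[Simulation in polynomial time]\label{thm:main}
There exist an absolute constant $C$ and a randomized algorithm with the following property. In the setting above, given $d,m,s,L,x_0,T_1,\dots,T_M$ and $\varepsilon\in(0,\frac14)$, the algorithm performs at most
\[
\big(s\,d\,m\,M\,L\,(1+T)\log(1/\varepsilon)\big)^{Cs}
\]
operations and returns $Y_1,\dots,Y_M\in\R^d$ which can be coupled with $X$ so that
\begin{equation}\label{eq:main}
\P\Big[\max_{i\le M}\|X_{T_i}-Y_i\|>\varepsilon\Big]\le\varepsilon+\P\big[\exists\,t\le T\colon X_t\notin K\big].
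\end{equation}
\end{theorem}

Since $L$ enters polynomially, it is cheap to enlarge $K$. If the coefficients are polynomials and $\sup_t\|X_t\|$ has all moments, then an $L^p$-error $\varepsilon$ costs $O(\varepsilon^{-\alpha})$ for every $\alpha>0$ (Corollary~\ref{cor:moments}). This applies to every polynomial example in \cite{HJ}. Under an energy inequality, the cost is polynomial in $d$, $T$ and $\log(1/\varepsilon)$ (Corollary~\ref{cor:energy}). We know of no published bound of this kind for general degenerate noise, even with globally Lipschitz coefficients.

Two limitations should be stated. The coupling in \eqref{eq:main} is essential, by the lower bounds quoted above, and the theorem says nothing about the rate of the scheme in \cite{HJ}. Moreover, our constant $C$ is enormous, so the result concerns complexity and does not supply a practical method.

We now describe the proof. One step of cubature on Wiener space (Lyons \& Victoir \cite{LV}) of high degree has an exponentially small error in total variation, provided that the current law is smooth along the noise vector fields. Past noise supplies this smoothness unless the Malliavin matrix grows abruptly. Theorem~\ref{thm:log} shows that abrupt growth is unlikely. It leads to a variant of Norris' lemma \cite{Norris} in which each further Lie bracket costs only a polynomial factor (Lemma~\ref{lem:brackets}). The resulting failure probability is not exponentially small. The scheme therefore tests for smoothness before every step, and it restarts from its current state when a test fails. The test sees only a slightly perturbed copy of the noise, so that conditioning on its outcome does not destroy the smoothness. This device is borrowed from differential privacy \cite{DR}.

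Chapter~\ref{ch:poly} contains the estimates which do not involve an SDE, together with a cubature formula that can be sampled quickly. Chapter~\ref{ch:scheme} analyzes the scheme and proves Theorem~\ref{thm:main}. Chapter~\ref{ch:ex} treats examples.

\section{Notation}

We write $\|\cdot\|$ for Euclidean and operator norms, $|\cdot|_\infty$ for the maximum norm and $\|\cdot\|_p$ for the norm of $L^p(\P)$. The letters $C,c$ denote positive absolute constants whose values may change.

For a word $v$ in the letters $0,\dots,m$, let $|v|$ be its length and let $\|v\|$ be $|v|$ plus its number of zeros. Put $W^0_t=t$ and let $S^v_{t,t'}$ be the iterated Stratonovich integral indexed by $v$ over $[t,t']$. The signature $S_{t,t'}=\sum_vS^v_{t,t'}e_v$ is a formal series in noncommuting variables $e_0,\dots,e_m$, and $S_{t,t''}=S_{t,t'}S_{t',t''}$. We write $y=S_{0,1}$ and let $y'$ be an independent copy.

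A \emph{polynomial} is a finite linear combination $P(g)=\sum_vc_vg^v$ of the coefficients of a series $g$. By the shuffle identities, a product of polynomials agrees on signatures with a polynomial. For $\lambda\in\C$, the dilation $\Delta_\lambda$ multiplies $g^v$ by $\lambda^{\|v\|}$. It preserves the shuffle identities, and $\Delta_\lambda y$ has the law of $S_{0,\lambda^2}$ when $\lambda$ is real.

We use the following standard inequalities.
\begin{itemize}
\item Nelson's inequality \cite[Chapter~5]{Janson}. If $W,\tilde W$ are jointly Gaussian Brownian motions with constant correlation $\varrho$, if $1<p\le q$ and if $\varrho^2\le\frac{p-1}{q-1}$, then $\|\E[F(\tilde W)|W]\|_q\le\|F(\tilde W)\|_p$.
\item Bonami's inequality \cite[Chapter~9]{OD}. A polynomial $Q$ of degree $k$ in independent uniform signs satisfies $\|Q\|_p\le p^{k/2}\|Q\|_2$ for $p\ge2$.
\item The Carbery--Wright inequality \cite[Theorem~8]{CW}. A nonzero polynomial $Q$ of degree at most $k$ in Gaussian variables, or a nonzero $L^2$-limit of such polynomials, satisfies $\P[|Q|\le\alpha\|Q\|_2]\le Ck\alpha^{1/k}$.
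\item Markov's polynomial inequality. If $Q$ has degree at most $k$ on $[0,a]$, then $\sup|Q'|\le2k^2a^{-1}\sup|Q|$.
\end{itemize}
Finally, let $k\ge2$ and let $u\ge0$ be plurisubharmonic near the polydisc $\{|z|_\infty\le\rho\}\subset\C^k$. Bounding the Poisson kernel gives
\begin{equation}\label{eq:poisson}
\sup_{|z|_\infty\le\rho/k}u(z)\le9\cdot\big(\text{mean of $u$ over }\{|z_1|=\dots=|z_k|=\rho\}\big).
\end{equation}

\chapter{Integrability properties of polynomials in iterated integrals}\label{ch:poly}

\section{Logarithmic derivatives of increasing polynomials}

We call a real polynomial $P$ \emph{increasing} if $t\mapsto P(S_{0,t})$ is almost surely positive and nondecreasing. The constants in the next theorem depend neither on $m$ nor on the degree of $P$.

\begin{theorem}[Moments of the logarithmic derivative]\label{thm:log}
For every $q\ge1$ there exist $p,C_q\in[2,\infty)$ with the following property. Let $P$ be an increasing polynomial such that $Q_t=P(S_{0,t})$ is continuously differentiable, and put
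\[
F=1+\sup_{|\lambda|\le400}\big\|\log^+\big(|P(\Delta_\lambda y)|/Q_0\big)\big\|_p .
\]
Then $\E[(t\dot Q_t/Q_t)^q]\le C_qF^p$ for all $t\in[0,4]$.
\end{theorem}

The proof needs two lemmas. For $\lambda\in\C^2$ and an independent copy $W'$ of $W$, put
\[
Y_1(\lambda)=(\Delta_{\lambda_1}y)(\Delta_{\lambda_2}y'),\qquad
Y_2(\lambda)=\text{signature of }\big((\lambda_1^2+\lambda_2^2)t,\ \lambda_1W_t+\lambda_2W'_t\big)_{t\le1}.
\]
The first lemma combines the maximum principle for the Lie ball with the use of complex Gaussian noise in hypercontractivity (compare \cite{Janson}).

\begin{lemma}[Complex time changes]\label{lem:lie}
Let $P$ be a polynomial, let $a\in\R$ and $p\ge2$, and put $u=(\log|P|-a)^+$ and $\Lambda=\sup_{|\zeta|\le100}\|u(\Delta_\zeta y)\|_p$. Then $\|u(Y_i(\lambda))\|_{2p}\le\Lambda$ for $i=1,2$ and $\|\lambda\|\le10$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:lie}]
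Let $Y$ be $Y_1$, $Y_2$, or the analogue $Y_3$ of $Y_2$ with three Brownian motions. Then $Y(w\lambda)=\Delta_wY(\lambda)$, and $Y(x)$ has the law of $\Delta_{\|x\|}y$ for real $x$. The function $w\mapsto u(Y(\lambda+w^2\bar\lambda))$ is subharmonic. For $|w|=1$ we have $\lambda+w^2\bar\lambda=wx$ with $x=2\operatorname{Re}(\bar w\lambda)$. Hence
\begin{equation}\label{eq:lie}
\|u(Y(\lambda))\|_{p'}\le\sup_{|\zeta|\le2\|\lambda\|}\|u(\Delta_\zeta y)\|_{p'}\qquad\text{for all }p'\ge1 .
\end{equation}
Now let $|\zeta|\le20$. The series $Y_3(\zeta,\sqrt2\zeta w,i\sqrt2\zeta w)$ is the dilation by $\zeta$ of the signature of $(t,W+\sqrt2w(W'+iW''))$. Its law given $W$ is the same for all $|w|=1$. Subharmonicity in $w$ gives
\[
u(\Delta_\zeta y)\le\E\big[u\big(Y_3(\zeta,\sqrt2\zeta,i\sqrt2\zeta)\big)\,\big|\,W\big].
\]
The integrand is a function of $W''$ and $(W+\sqrt2W')/\sqrt3$. The latter has correlation $1/\sqrt3$ with $W$, and $\frac13\le\frac{p-1}{2p-1}$. Nelson's inequality and \eqref{eq:lie} thus give $\|u(\Delta_\zeta y)\|_{2p}\le\Lambda$. Another application of \eqref{eq:lie}, with $p'=2p$, finishes the proof.
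\end{proof}

For a series $g$ with $P(g)>0$ and for $R>0$ define
\[
f(g,R)=\big\|\log^+\big(|P(g\,\Delta_{R\zeta}y')|/P(g)\big)\big\|_p ,
\]
where the norm is taken over $y'$ and an independent uniform point $\zeta$ of the unit circle.

\begin{lemma}[Contraction between scales]\label{lem:contract}
For every $\kappa\in(0,1)$ there exists $p\ge2$ such that $\E[f(y,1)^p]\le\kappa f(1,200)^p$ for every increasing polynomial $P$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:contract}]
Write $u_a=(\log|P|-a)^+$. Put $a=\log P(1)$ and let $\Lambda$ be as in Lemma~\ref{lem:lie}. We may assume $\Lambda>0$. Since $\zeta\mapsto\E[u_a(\Delta_\zeta y)^p]$ is subharmonic, $\Lambda^p\le3f(1,200)^p$. Put $\beta=(\kappa/6)^2$ and choose $b\ge a$ with
\[
\P[\log P(y)<b]\le\beta\le\P[\log P(y)\le b].
\]
Because $P$ is increasing, $\P[u_b(\Delta_xy)=0]\ge\beta$ for all $x\in[-1,1]$.

\emph{Step 1.} We claim that $\E[u_b(\Delta_xy)^p]\le\kappa_p\Lambda^p$ for $x\in[-1,1]$, where $\kappa_p$ depends only on $\beta,p$ and tends to $0$ as $p\to\infty$.

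The function $h(\varphi)=u_b(Y_2(x\cos\varphi,x\sin\varphi))$ is subharmonic, and $\|h(\varphi)\|_{2p}\le\Lambda$ for $|\operatorname{Im}\varphi|\le1$ by Lemma~\ref{lem:lie}. Let $H$ be its maximum on the rectangle $|\operatorname{Re}\varphi|\le3$, $|\operatorname{Im}\varphi|\le\frac12$. The mean value inequality for $h^p$ gives $\E[H^p]\le C\Lambda^p$. Put $\gamma=c\beta^2/\sqrt p$ and $B=\{h(0)>(1-\gamma)\Lambda\}$, and suppose that $\P[B]\ge e^{-p}$.

Let $I$ be the interval $|\varphi-\frac\pi2|\le\beta/(4\sqrt p)$. For $\varphi\in I$, consider the law of $W\cos\varphi+W'\sin\varphi$ given $B$. By Nelson's inequality, its density with respect to Wiener measure has $L^2$-norm at most
\[
\|\one_B/\P[B]\|_{1+\cos^2\varphi}\le e^{p\cos^2\varphi}.
\]
The $L^1$-distance of this density from $1$ is therefore at most $(e^{\beta^2/8}-1)^{1/2}\le\beta/2$. Hence $\P[h(\varphi)=0\,|\,B]\ge\beta/2$. It follows that, with conditional probability at least $\beta/4$, the function $h$ vanishes on a subset of $I$ of measure at least $\beta|I|/4=\beta^2/(8\sqrt p)$.

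In the rectangle slit along $[1,2]$, harmonic measure from $0$ has a density on $I$ that is bounded below by an absolute constant. For small $c$ we thus have $h(0)\le(1-2\gamma)H$ on this event, and so $H\ge(1+\gamma)\Lambda$. Whether or not $\P[B]\ge e^{-p}$, we conclude that
\[
\P[B]\le e^{-p}+C\beta^{-1}(1+\gamma)^{-p}.
\]
The Cauchy--Schwarz inequality gives $\E[h(0)^p]\le((1-\gamma)^p+\P[B]^{1/2})\Lambda^p$. This proves the claim, since $p\gamma\to\infty$.

\emph{Step 2.} Let $\lambda=(1,\zeta)$ with $|\zeta|=1$, and put $\lambda(w)=w\operatorname{Im}\lambda-w^2\operatorname{Re}\lambda$, so that $\lambda(i)=\lambda$. The subharmonic function $w\mapsto\|u_b(Y_1(\lambda(w)))\|_p$ is at most $\Lambda$ for $|w|\le2$ by Lemma~\ref{lem:lie}. For $w\in[-\frac13,\frac13]$ the vector $\lambda(w)$ is real and has norm at most one, so the function is at most $\kappa_p^{1/p}\Lambda$ by Step~1. The two-constants theorem gives an absolute $\omega\in(0,1)$ with
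\[
\E[u_b(y\Delta_\zeta y')^p]\le\big(1-\omega(1-\kappa_p^{1/p})\big)^p\Lambda^p=:\kappa_p'\Lambda^p .
\]
Here $\kappa'_p\to0$, because $p(1-\kappa_p^{1/p})\to\infty$.

\emph{Step 3.} We have $u_{\log P(y)}\le u_b$ outside an event of probability at most $\beta$, and always $u_{\log P(y)}\le u_a$. Step~2, Lemma~\ref{lem:lie} and the Cauchy--Schwarz inequality give $\E[f(y,1)^p]\le(\kappa'_p+\sqrt\beta)\Lambda^p$. It remains to choose $p$ with $\kappa_p'\le\kappa/6$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:log}]
Take $p$ from Lemma~\ref{lem:contract} with $\kappa=200^{-2q-2}$. Fix $t\in(0,4]$ and $j\ge1$. Put $h_i=200^{-2i}h_0$, where $h_0\in[t/2,t]$ is chosen so that $h_0+\dots+h_{j-1}=t$. Put $t_i=h_0+\dots+h_{i-1}$ and $f_i=f(S_{0,t_i},200\sqrt{h_i})$. Given the path up to $t_i$, the polynomial $g\mapsto P(S_{0,t_i}\Delta_{\sqrt{h_i}}g)$ is almost surely increasing. Hence $\E[f_{i+1}^p]\le\kappa\E[f_i^p]$, and
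\[
\P[f_j>1]\le\kappa^jF^p .
\]
Let $y'$ be independent of $W$. The coefficient of $\lambda^2$ in $P(S_{0,t}\Delta_\lambda y')$ equals $\dot Q_t$ almost surely, because $\lambda^{-2}(P(S_{0,t}\Delta_\lambda y')-Q_t)\to\dot Q_t$ in probability as $\lambda\downarrow0$. If $f_j\le1$, there is such a realization of $y'$ for which $\log^+(|P(S_{0,t}\Delta_\lambda y')|/Q_t)$ has mean at most $1$ on the circle $|\lambda|=200\sqrt{h_j}$. Then $|P(S_{0,t}\Delta_\lambda y')|\le e^3Q_t$ on the disc of half that radius, and Cauchy's estimate gives $t\dot Q_t/Q_t\le C\,200^{2j}$. Summing the resulting tail bounds over $j$ proves the theorem.
\end{proof}

\section{Coefficients and typical values}

The next lemma recovers the coefficients of a polynomial from a bound which holds with probability one half.

\begin{lemma}[Coefficient bounds]\label{lem:coef}
Let $b\ge\max(m,2)$ be an integer and let $P(g)=\sum_{\|v\|\le b}c_vg^v$ with $c_v\in\R^d$. Suppose that, with probability at least $\frac12$, we have $\|P(\Delta_{i/(2b^2)}y)\|\le1$ for all $i=0,\dots,2b^2$. Then $\|c_v\|\le2b^{C\|v\|}$ for all $v$.
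\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:coef}]
By taking scalar products we may assume $d=1$. On the given event, Markov's polynomial inequality shows that $|P(\Delta_\lambda y)|\le2$ for $\lambda\in[0,1]$. It then shows that the part $P_k$ of $P$ of weight $k$ satisfies $|P_k(y)|\le2(2b^2)^k$. The Carbery--Wright inequality gives $\|P_k(y)\|_2\le2b^{Ck}$.

Put $\chi_j=W^j_1$ for $j\ge1$ and $\chi_0=1-\frac12\sum_j((W^j_1)^2-1)$. For each letter $j$, the coefficient of $\lambda^{\|j\|}$ in $\E[\chi_j\Delta_\lambda y]$ is $e_j$. Let $v=v_1\cdots v_l$ have weight $k$ and let $y_1,\dots,y_l$ be independent copies of $y$. Then $c_v$ is the coefficient of $\prod_i\lambda_i^{\|v_i\|}$ in
\[
\E\Big[P_k(\Delta_{\lambda_1}y_1\cdots\Delta_{\lambda_l}y_l)\prod_{i}\chi_{v_i}(y_i)\Big].
\]
For $\lambda\in[0,1/b]^l$ the argument of $P_k$ has the law of $\Delta_{\|\lambda\|}y$, so this expectation has modulus at most $(1+m)^{l/2}\|P_k(y)\|_2$. Applying Markov's polynomial inequality $k$ times gives the assertion.
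\end{proof}

\section{Plurisubharmonic functions at Gaussian points}

The following lemma is related to Kane's observation \cite{Kane} that a polynomial is nearly constant around a typical Gaussian point.

\begin{lemma}[Local upper bounds]\label{lem:const}
Let $k\ge2$, $\Lambda,R\ge1$ and $\rho\in(0,\frac14]$. Let $U$ be continuous and plurisubharmonic on $\{|z|_\infty<R+2\}\subset\C^k$ with $|U|\le\Lambda$. Then a standard Gaussian vector $x$ in $\R^k$ satisfies
\[
\P\Big[|x|_\infty\le R,\ \sup_{|z|_\infty\le\rho/k}U(x+z)>U(x)+2\Big]\le C\Lambda^2\big(\sqrt{k\rho}+ke^{-R^2/2}\big).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:const}]
For an integer $l$ with $|l|\le\Lambda+1$ put $u_l=(U-l)^+$. Let $z=a+ib$ lie on the torus of radius $\rho$, and let $|x|_\infty\le R$. Apply the maximum principle to $\lambda\mapsto u_l(x+a+\lambda b)$ on the upper half disc of radius $\rho^{-1/2}$. Its arc has harmonic measure at most $C\sqrt\rho$ from $i$. So there is a subprobability measure $\omega$ on its diameter with
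\[
u_l(x+z)\le\int u_l(x+a+\lambda b)\,\omega(d\lambda)+C\Lambda\sqrt\rho .
\]
Each shift $a+\lambda b$ has maximum norm at most $1$ and changes the law of $x$ by at most $C\sqrt{k\rho}$ in total variation. Let $E_l(x)\ge0$ be the mean of $u_l(x+z)$ over the torus, minus $u_l(x)$. We obtain
\[
\E[\one_{\{|x|_\infty\le R\}}E_l(x)]\le C\Lambda\big(\sqrt{k\rho}+ke^{-R^2/2}\big).
\]
Outside an event of the asserted probability, all $E_l(x)$ are thus at most $\frac19$. Now take $l=\lceil U(x)\rceil$ and use \eqref{eq:poisson}.
\end{proof}

\section{A cubature formula that can be sampled}

A \emph{polygon} is a piecewise linear path $\gamma=(\gamma^0,\dots,\gamma^m)$ starting at $0$ for which $\gamma^0$ is nondecreasing and ends at $1$. We denote its $\ell^1$-length by $\len\gamma$ and its signature by $S(\gamma)$, and we parametrize it by $[0,1]$ at constant speed. A \emph{sign change} replaces $\gamma^j$ by $-\gamma^j$ for some $j\ge1$.

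Cubature formulas on Wiener space exist in every degree \cite{LV}; see \cite{HT,KCF} for numerical constructions. Their moment conditions are exponentially many, so we sample a formula without listing it. As in exact simulation (see \cite{BJL,CCRZ} and the references there), we randomize a series and then use rejection.

\begin{lemma}[Sampling a cubature formula]\label{lem:cub}
Let $b\ge\max(m,C)$ be an integer. There exist a signed measure $\nu$ and a probability measure $\nu^+$ on polygons such that:
\begin{itemize}
\item[(i)] $\int S^v\,d\nu=\E[y^v]$ for $|v|\le b$, and $\int\len^k\,d|\nu|\le2b^{Ck}$ for $k\le b$;
\item[(ii)] $\|\nu-\nu^+\|_{\rm TV}\le C2^{-b}$;
\item[(iii)] $\nu^+$ is invariant under sign changes, is carried by polygons with length and number of pieces at most $b^C$, and can be sampled with $b^C$ operations.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:cub}]
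We compute modulo words longer than $b$. Let $a$ be a negative power of $b$, chosen below, and put $\Lambda=3/a^2$. Take a Poisson process of points $(u,j,x)\in[0,1]\times\{1,\dots,m\}\times[-1,1]$ with intensity $\frac12\Lambda\,du\,dx$ for each $j$. Let $\mathcal N$ be the number of points. Let $\gamma$ move in direction $e_0$, with a segment $axe_j$ inserted at time $u$ for each point. Then $\E[S(\gamma)]=e^{\mathsf A}$, where
\[
\mathsf A=e_0+\frac12\sum_je_j^2-\sum_j\sum_{k\ge4\text{ even}}c_ke_j^k,\qquad c_k=-\frac{\Lambda a^k}{(k+1)!}.
\]
On the other hand, $\E[y]=\exp(e_0+\frac12\sum_je_j^2)$; see \cite{LV}. For a word $v$ of length $l$ and for $0\le u_1\le\dots\le u_l\le1$ put
\[
G_v(u)=e^{u_1\mathsf A}e_{v_1}e^{(u_2-u_1)\mathsf A}\cdots e_{v_l}e^{(1-u_l)\mathsf A}.
\]
Let $\Theta$ be an independent Poisson process of points $(u,j,k)$, with intensity $du/(mb)$ for each $j$ and each even $k\in[4,b]$. Its total intensity $\pi_0$ is at most one. Reading its points in time order, form $v$ by concatenating the words $j^k$, and form $u$ by repeating each time $k$ times. The Dyson series then reads
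\begin{equation}\label{eq:dyson}
\E[y]=e^{\mathsf A}+e^{\pi_0}\,\E\Big[\one_{\{1\le l\le b\}}\,G_v(u)\prod_{\Theta}(mbc_k)\Big].
\end{equation}

Next we represent $G_v(u)$ by a weight on $\gamma$. Put $\lambda=(b+1)^{-2}$. The reproducing kernel of the Legendre polynomials provides an explicit odd polynomial $\chi$ on $[-1,1]$ and an explicit polynomial $\kappa$ on $[0,\lambda]$, both bounded by $b^C$, such that
\[
\tfrac12\int_{-1}^1\chi(x)x^k\,dx=\one_{\{k=1\}},\qquad\int_0^\lambda\kappa(x)x^k\,dx=\one_{\{k=0\}}\qquad(0\le k\le b).
\]
Extend $\kappa$ by zero. Let $g_0(u),\dots,g_l(u)$ be the gaps of $0,u_1,\dots,u_l,1$, and let $i_*$ index a largest one. Put $\kappa_u(u')=\prod_{i\ne i_*}\kappa(g_i(u')-g_i(u))$. Since $l\lambda<g_{i_*}(u)$, this function is supported in the ordered simplex. Since $G_v$ is a polynomial of degree at most $b$, we have $\int\kappa_u(u')G_v(u')\,du'=G_v(u)$. Define
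\[
I=\sum\kappa_u(u')\prod_{i=1}^l\frac{\chi(x_i)}{\Lambda a},
\]
where the sum runs over the time-ordered tuples of points $(u_i',v_i,x_i)$ of the first process. The multivariate Mecke formula \cite[Theorem~4.4]{LP} gives $\E[IS(\gamma)|\Theta]=G_v(u)$. Put $w=e^{\pi_0}I\prod_\Theta(mbc_k)$ if $1\le l\le b$, and $w=0$ otherwise. By \eqref{eq:dyson}, the measure $\nu=\E[(1+w)\one_{\{\gamma\in\cdot\}}]$ has the required signature moments.

Condition on everything except the signs of the marks $x$. Then $I$ is a multilinear polynomial of degree $l$ in these signs. By Bonami's inequality, its conditional $L^b$-norm is at most $(b^C\sqrt{\mathcal N/\Lambda})^l$, where $C$ does not depend on $a$. Moreover, $\prod_\Theta(mb|c_k|)\le(b^2\sqrt a)^l$. We can therefore choose $a$ so that $\|w\|_2\le1$ and so that the conditional $L^b$-norm of $w$ is at most $\frac12$ on $\{\mathcal N\le3m\Lambda\}$. The complement of this event has probability at most $e^{-m\Lambda}\le4^{-b}$. Since $\len\gamma\le1+a\mathcal N$, assertion (i) follows.

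To sample $\nu^+$, draw $(\gamma,\Theta)$ and reject it if $\mathcal N>3m\Lambda$. Otherwise accept $\gamma$ with probability $(1+\bar w)/2$, where $\bar w$ is the nearest point to $w$ in $[-1,1]$. After $2b$ rejections return the segment $e_0$. The preceding bounds give (ii). Every letter occurs an even number of times in $v$, so $w$ is invariant under sign changes. Finally, $\kappa_u$ is a product of functions of consecutive gaps, so $I$ is computed by $l$ multiplications of a vector by a matrix of size $\mathcal N$. This proves (iii).
\end{proof}

For a polygon $\gamma$ and $\xi\in\R^m$, let $\gamma[\xi]$ be the polygon with components $\gamma^0$ and $\gamma^j+(\xi^j-\gamma^j_1)\gamma^0$. Its increment is $(1,\xi)$. For an independent standard Gaussian $\xi$, the same operation preserves the law of Brownian motion. If $|v|\le b/2$, the shuffle identities express $S^v(\gamma[\xi])$ through $\xi$ and the $S^w(\gamma)$ with $|w|\le b$. Hence
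\begin{equation}\label{eq:cub}
\int\E\big[S^v(\gamma[\xi])\big]\,\nu(d\gamma)=\E[y^v]\qquad\text{for }|v|\le b/2 .
\end{equation}

\chapter{Convergence properties of a restarted cubature scheme}\label{ch:scheme}

We first treat a short time interval, in coordinates in which the drift has been removed. Section~\ref{sec:global} reduces Theorem~\ref{thm:main} to this case.

\section{Setting and assumptions}\label{sec:setting}

Let $n\ge\max(d,m)$ be an integer and put
\[
\delta=2^{-n},\qquad A=n^{C_1},\qquad\rho_3=n^{-C_2},\qquad N=n^{C_3},\qquad\eta=n^{-C_4}.
\]
The absolute integers $C_1<C_2<C_3<C_4$ are chosen in this order, each sufficiently large. After that, $n$ is assumed to exceed an absolute constant. Put
\[
\bar d=d+mA,\quad\rho_2=10^{-4}\rho_3,\quad\rho_1=\rho_2/(\bar d+1),\quad\rho_0=\rho_1/n^2,\quad r=N^{-1/10}.
\]
The symbol $\pp_0$ denotes a power of $n$ whose exponent is independent of $C_1,\dots,C_4$. The symbol $\pp$ denotes a power of $n$ whose exponent may depend on $C_1$ and $C_2$ only. Both may change from line to line.

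Let $V_1,\dots,V_m$ be holomorphic maps from $\{|t|<1/\eta,\ \|x\|<1\}\subset\C\times\C^d$ to $\C^d$ which are real at real points and bounded by $\eta$. We consider
\begin{equation}\label{eq:local}
dX_t=\sum_{j=1}^mV_j(t,X_t)\circ dW^j_t .
\end{equation}
To define real flows everywhere, we multiply the $V_j$ by a smooth cutoff in $x$ which equals one for $\|x\|\le\frac34$ and is supported in the open unit ball. Let $\mathcal P_{t,t'}$ be the resulting transition operators.

Write $\hat t=t+\delta^2$. Define $0=t_0<\dots<t_N=1$ by $\hat t_k=\delta^2(1+\theta)^k$. Then $\theta\le2n/N$ and $h_k:=t_{k+1}-t_k=\theta\hat t_k$. Put
\[
\vartheta=\sqrt\theta/r\le\sqrt{2n}\,N^{-2/5}.
\]
Group the steps into $A$ consecutive intervals $I_1,\dots,I_A$ of $N/A$ steps each, called \emph{cells}. Let $i(k)$ be the index of the cell containing $[t_k,t_{k+1}]$, and put $\alpha_k=(h_k/|I_{i(k)}|)^{1/2}$. The numbers $\alpha_k^2$ sum to one over each cell.

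A \emph{driver} is a polygon or a Brownian path $(u,B_u)_{u\le1}$ with its Stratonovich iterated integrals. Its \emph{size} is the least $R$ such that $\sum_{|v|=l}|S^v_{u,u'}|\le(R|u'-u|^{2/5})^l$ for $l=1,2$ and all $u<u'$. A polygon has size at most its length. A Brownian driver has size at most $n^3$ outside an event of probability $\delta^{10}$, by the Gaussian tails of the H\"older rough path norm of each pair of coordinates \cite[Chapter~13]{FV}. We use Davie's estimate \cite{DavieR} in the following form, and recall the argument to show that no dimension enters.

\begin{lemma}[One step of a holomorphic flow]\label{lem:flow}
Let $U_0,\dots,U_m$ be holomorphic vector fields bounded by $b$ on a complex Euclidean ball with centre $z$ and radius $a$. Let $\gamma$ be a driver of size at most $R$, and suppose that $\epsilon=Rb/a\le c$. Then the solution of $dz_u=\sum_iU_i(z_u)\,d\gamma^i_u$ started at $z$ exists on $[0,1]$, stays within distance $Ca\epsilon$ of $z$, is holomorphic in its initial value, and satisfies
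\[
\Big\|z_1-z-\sum_iS^i(\gamma)U_i(z)-\sum_{i,j}S^{ij}(\gamma)(U_j'U_i)(z)\Big\|\le Ca\epsilon^3 .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
Rescale so that $a=R=1$. On the ball of radius $\frac12$ the first three derivatives of the $U_i$ are bounded by $C\epsilon$. Up to the exit time from this ball, let $E_{u,w}$ be the error of the displayed expansion over $[u,w]$. For the midpoint $v$, Chen's identity and Taylor's formula give
\[
\|E_{u,w}-E_{u,v}-E_{v,w}\|\le C\epsilon\|E_{u,v}\|+C\epsilon^3|w-u|^{6/5}.
\]
The finite number $E=\sup\|E_{u,w}\|/|w-u|^{6/5}$ thus satisfies $E\le(2^{-1/5}+C\epsilon)E+C\epsilon^3$. This gives the bounds and rules out an exit. Holomorphy passes from polygons to Brownian drivers by Wong--Zakai approximation.
\end{proof}

\emph{Data} consist of a vector $G\in\R^d$ and drivers $\gamma_0,\dots,\gamma_{N-1}$. For
\[
z=(z_0,z_1,\dots,z_A)\in\C^d\times(\C^m)^A=\C^{\bar d}
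\]
put $\Phi_0(z)=\delta(G+z_0)$. Let $\Phi_{k+1}(z)$ be the endpoint of the solution, started at $\Phi_k(z)$, of
\begin{equation}\label{eq:step}
dx=\sqrt{h_k}\sum_{j=1}^mV_j(t_k+h_k\gamma_k^0,x)\big(d\gamma_k^j+\alpha_kz^j_{i(k)}\,d\gamma_k^0\big).
\end{equation}
For $k<N$ we call $z'=(z_0,\dots,z_{i(k)-1})$ the \emph{old coordinates}, and we write $\partial$ for the derivative with respect to $z'$. Define
\[
\cV_k(z)=\det\big(\partial\Phi_k\partial\Phi_k^*\big),\qquad
\cW_k(z,\zeta)=\det\Big(\partial\Phi_k\partial\Phi_k^*+r^2\hat t_k\sum_jV_jV_j^*\Big),
\]
where $V_j$ is evaluated at $(t_k+\zeta r^2\hat t_k,\Phi_k(z))$ and $|\zeta|\le1$. By the Cauchy--Binet formula, $\log\cW_k$ is plurisubharmonic.

Take $\nu,\nu^+$ from Lemma~\ref{lem:cub} with $b=24n$. Fix an absolute $C_0\ge3$ such that $\len\gamma[\xi]\le n^{C_0}$ for $\nu^+$-almost all $\gamma$ and all $|\xi|_\infty\le2n$. Data are \emph{moderate} if $|G|_\infty\le2n$ and all drivers have size at most $n^{C_0}$. For such data and $|z|_\infty\le4n$, Lemma~\ref{lem:flow}, with $\eta t$ as an extra coordinate, shows that the $N$ steps together move any point of norm at most $\frac12$ by at most $\pp_0N\eta$. By the choice of $C_4$ and Cauchy's estimates, for $|z|_\infty\le3n$,
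\begin{equation}\label{eq:apriori}
\|\Phi_k(z)\|\le\tfrac14,\qquad e^{-3n^2}\le(\delta/2)^{2d}\le\cV_k\le\cW_k\le2^d .
\end{equation}
The lower bound comes from the derivative in $z_0$.

\section{The stopped scheme}

One \emph{attempt} consists of the following steps.
\begin{enumerate}
\item Draw independently standard Gaussian vectors $G\in\R^d$, $\Xi\in\R^{\bar d}$ and $\xi_k\in\R^m$, and polygons $\beta_k$ with law $\nu^+$. Let $\tilde\Phi_k$ be the maps belonging to the data $G$, $\beta_k[\xi_k]$, and put $\tilde X_k=\tilde\Phi_k(0)$.
\item Put $G^\sharp=G+\rho_0\Xi_0$ and $\xi_k^\sharp=\xi_k+\rho_0\alpha_k\Xi_{i(k)}$. The maps belonging to the perturbed data $G^\sharp$, $\beta_k[\xi_k^\sharp]$ are $\Psi_k(z)=\tilde\Phi_k(z+\rho_0\Xi)$.
\item For $k=0,\dots,N-1$ perform test $k$. It fails if $G^\sharp$ or some $\xi_l^\sharp$ with $l<k$ has maximum norm above $2n$. Otherwise draw $n^5$ independent uniform points $(z,\zeta)$ from the torus of radius $\rho_2$ in $\C^{\bar d+1}$. At each point compute $\cW_k(z,\zeta)/\cV_k(0)$ for $\Psi_k$ up to a factor $2$, using only $G^\sharp$ and $(\xi_l^\sharp,\beta_l)_{l<k}$. The test is passed if all computed values are at most $100$.
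\item Let $k_*$ be the index of the first failed test, or $N$ if there is none. Return $(t_{k_*},\tilde X_{k_*})$.
\end{enumerate}

\begin{prop}[Properties of an attempt]\label{prop:attempt}
In the setting of Section~\ref{sec:setting} the following hold.
\begin{itemize}
\item[(i)] $\P[k_*=N]\ge\frac12$.
\item[(ii)] For all $k<N$ and all measurable $f\colon\R^d\to[0,1]$,
\[
\Big|\E\Big[\one_{\{k_*>k\}}\big(f(\tilde X_{k+1})-\mathcal P_{t_k,t_{k+1}}f(\tilde X_k)\big)\Big]\Big|\le\delta^2 .
\]
\end{itemize}
\end{prop}

Part (ii) is proved in Section~\ref{sec:error} and part (i) in Section~\ref{sec:success}. Both proofs use the property that the tests check.

\begin{definition}[Regularity]
For moderate data we say that $\Phi_k$ is \emph{$(\rho,B)$-regular} if $\cW_k(z,\zeta)\le B\,\cV_k(0)$ whenever $|z|_\infty\le\rho$ and $|\zeta|\le\rho$.
\end{definition}

A regular map plays the role of the scaling maps of Nagel, Stein \& Wainger \cite{NSW}.

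\begin{lemma}[Lifting the vector fields]\label{lem:lift}
Let $\rho\le1$ and let $\Phi_k$ be $(\rho,1000)$-regular. On the set $|z|_\infty\le\rho/200$, $|\zeta|\le\rho$ we have $\cV_k(z)\ge\cV_k(0)/4$, and there are holomorphic vector fields $U_j(\zeta,z)$ in the old coordinates with
\[
\partial\Phi_k(z)\,U_j(\zeta,z)=V_j(t_k+\zeta r^2\hat t_k,\Phi_k(z)),\qquad\sqrt{h_k}\,\|U_j\|\le64\sqrt d\,\vartheta .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:lift}]
Let the columns of $E$ be an orthonormal basis of the row space of $\partial\Phi_k(0)$, and put $q(z)=\det(\partial\Phi_k(z)E)$. Then $|q(0)|^2=\cV_k(0)$ and $|q(z)|^2\le\cV_k(z)\le1000|q(0)|^2$. Schwarz's lemma gives $|q(z)|\ge|q(0)|/2$ for $|z|_\infty\le\rho/200$. Put $U_j=E(\partial\Phi_kE)^{-1}V_j$. Every $d\times d$ minor of $(\partial\Phi_kE,\,r\hat t_k^{1/2}V_j)$ has modulus at most $\cW_k^{1/2}\le32|q(0)|$. Cramer's rule gives the bound on $U_j$.
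\end{proof}

\section{The error of one step}\label{sec:error}

\begin{proof}[Proof of Proposition~\ref{prop:attempt}(ii)]
\emph{Step 1: a passed test certifies regularity.} Condition on the perturbed data before step $k$, and suppose that they are moderate. For $\Psi_k$ consider the plurisubharmonic function $u=\log^+(\cW_k/(200\cV_k(0)))$. It is at most $4n^2$ by \eqref{eq:apriori}. If $\{u>0\}$ covers more than a fraction $n^{-3}$ of the torus, the test is passed with probability at most $e^{-n^2}$. Otherwise $u\le36/n\le1$ on the polydisc of radius $\rho_1$, by \eqref{eq:poisson}, and $\Psi_k$ is $(\rho_1,1000)$-regular.

\emph{Step 2: the conditional law is smooth.} Let $\mathcal G$ be generated by $G^\sharp$, $(\xi_l^\sharp,\beta_l)_{l<k}$, $\Xi_{i(k)}$ and the points drawn in tests $0,\dots,k$. Then $\{k_*>k\}$ and $\Psi_k$ are $\mathcal G$-measurable, and $\tilde X_k=\Psi_k(-\rho_0\Xi)$. The pair $(\xi_k,\beta_k)$ is independent of $\mathcal G\vee\sigma(\Xi)$.

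Let $x^\sharp$ consist of $G^\sharp$ and the sums of $\alpha_l\xi_l^\sharp$ over the cells $I_1,\dots,I_{i(k)-1}$. It is the sum of $\rho_0\Xi'$ and an independent standard Gaussian vector, where $\Xi'$ is the old part of $\Xi$. So the law of $\Xi'$ given $\mathcal G$ is Gaussian with mean $\rho_0x^\sharp/(1+\rho_0^2)$ and covariance $(1+\rho_0^2)^{-1}I$. At the price of an error $\delta^3$, we may restrict to the $\mathcal G$-event on which $k_*>k$, $\Psi_k$ is $(\rho_1,1000)$-regular, $|x^\sharp|_\infty\le n$ and $|\Xi_{i(k)}|_\infty\le n$.

Multiply the conditional density of $z'=-\rho_0\Xi'$ by a cutoff in each standardized coordinate. We take a cutoff which equals one on $[-n,n]$, vanishes outside $[-n-1,n+1]$, and has $l$-th derivative at most $(Cn)^l$ for $l\le8n$; repeated convolution gives such a function. This removes mass at most $\delta^3$. The resulting function $g$ is supported in $|z'|_\infty\le\rho_1/400$ and satisfies $\int|\partial^\alpha g|\le\pp^{|\alpha|}$ for $|\alpha|\le8n$. Let $\pi$ be the image of $g\,dz'$ under $\Psi_k$, with $z_{i(k)}=-\rho_0\Xi_{i(k)}$ held fixed.

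Regard $\mathsf V_j(u)=\sqrt{h_k}V_j(t_k+h_ku,\cdot)$ as a differential operator. For complex $|u|\le2$ we have $|\vartheta^2u|\le\rho_1$, and Lemma~\ref{lem:lift} gives
\[
(\mathsf V_j(u)f)\circ\Psi_k=\sqrt{h_k}\,U_j(\vartheta^2u,\cdot)(f\circ\Psi_k).
\]
Integrating by parts $l\le8n$ times produces at most $(\bar d(l+1))^l$ products of derivatives of $g$ and of the $U_j$, each of total order $l$. Cauchy's estimates therefore show that
\begin{equation}\label{eq:smooth}
\Big|\int\mathsf V_{j_1}(u_1)\cdots\mathsf V_{j_l}(u_l)f\,d\pi\Big|\le(\pp\vartheta)^l\sup|f|
\end{equation}
for all smooth bounded $f$ and all $|u|_\infty\le2$.

\emph{Step 3: the expansions agree.} We are bounding a total variation norm, so we may assume that $f$ is smooth with compact support. Denote the integral in \eqref{eq:smooth} by $F_j(u)$. For a polygon $\gamma$, let $\varphi_{w}$ be the flow of \eqref{eq:step} with $z=0$ from parameter $w$ to parameter $1$. It satisfies
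\[
\partial_w(f\circ\varphi_w)=-\sum_j\dot\gamma^j_w\,\mathsf V_j(\gamma^0_w)(f\circ\varphi_w).
\]
Iterate this identity $8n$ times and apply \eqref{eq:smooth} to $f\circ\varphi_w$ in the remainder. This gives
\begin{equation}\label{eq:exp1}
\int f\circ\varphi_0\,d\pi=\sum_{l<8n}\sum_{j}\int_{w_1<\dots<w_l}F_j(\gamma^0_{w_1},\dots,\gamma^0_{w_l})\,d\gamma^{j_1}_{w_1}\cdots d\gamma^{j_l}_{w_l}+O\big((\pp\vartheta\len\gamma)^{8n}\big).
\end{equation}
Iterating the backward Kolmogorov equation $4n$ times gives, in the same way,
\begin{multline}\label{eq:exp2}
\int\mathcal P_{t_k,t_{k+1}}f\,d\pi\\
=\sum_{l<4n}2^{-l}\sum_j\int_{u_1<\dots<u_l}F_{j_1j_1\cdots j_lj_l}(u_1,u_1,\dots,u_l,u_l)\,du+O\big((\pp\vartheta)^{8n}\big).
\end{multline}
Replace each $F_j$ by its Taylor polynomial of total degree less than $4n$. On $[0,1]^l$ the error is at most $2\delta^4(\pp\vartheta)^l$. The sum in \eqref{eq:exp1} then becomes a linear combination of the $S^v(\gamma)$ with $|v|\le12n$. By the It\^o--Stratonovich conversion, its mean for a Brownian driver is the corresponding sum in \eqref{eq:exp2}. By \eqref{eq:cub}, the same is true for $\gamma=\beta[\xi]$ with $\beta$ integrated against $\nu$.

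Choose $C_3$ so that $\pp\vartheta$ is small. By Lemma~\ref{lem:cub}(i), all error terms then integrate to $O(\delta^4)$. Replacing $\nu$ by $\nu^+$ costs $O(\delta^{24})$. Together with Steps 1 and 2 this proves (ii).
\end{proof}

\section{Regularity for Brownian data}

Let $X$ solve \eqref{eq:local} on $[0,4]$ with $X_0=\delta G$, where $G$ is fixed and $|G|_\infty\le n$. Let $(\mathcal F_t)$ be the Brownian filtration and let $J_t$ be the Jacobian of the flow. Define
\[
V_{j,\emptyset}=V_j,\qquad V_{j,0v}=\partial_tV_{j,v},\qquad V_{j,iv}=[V_i,V_{j,v}]\quad(i\ge1).
\]
Put $Z^{j,v}_t=J_t^{-1}V_{j,v}(t,X_t)$ and $Z^j=Z^{j,\emptyset}$, so that $dZ^{j,v}=\sum_{i=0}^mZ^{j,iv}\circ dW^i$. Define
\[
\cM_t=\delta^2I+\sum_j\int_0^tZ^j_u(Z^j_u)^*\,du,\qquad\ell_t=\frac{d}{dt}\log\det\cM_t=\sum_j\|\cM_t^{-1/2}Z^j_t\|^2 .
\]
For $t\le t'$ put $\hat Z^j_{t,t'}=\sum_{|v|<n}Z^{j,v}_tS^v_{t,t'}$.

Let $\Omega_0$ be the event that $\|X_t\|\le\frac14$ and $\|J_t-I\|\le n^{-2}$ for all $t\le4$. The exponential martingale inequality gives $\P[\Omega_0^c]\le\delta^{10}$. For $\|x\|\le\frac12$, $|t|\le4$ and $1\le|v|\le n+1$, Cauchy's estimates on nested domains give $\|V_{j,v}\|\le\eta(C|v|\eta)^{|v|}\le\eta^{|v|/2}$. The difference $Z^j_{t'}-\hat Z^j_{t,t'}$ is a sum of at most $(Cm)^n$ iterated It\^o integrals, with integrands $Z^{j,v}$ where $|v|\in\{n,n+1\}$. Stopping these integrals and using the Burkholder--Davis--Gundy inequality, we get
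\begin{equation}\label{eq:trunc}
\big\|\one_{\Omega_0}(Z^j_{t'}-\hat Z^j_{t,t'})\big\|_{20}\le(Cm\sqrt\eta)^n\le\delta^{10}.
\end{equation}
We shrink $\Omega_0$ so that on it also $\sum_j\int_0^4\|Z^j_t-\hat Z^j_{0,t}\|^2dt\le\delta^2/2$. Then still $\P[\Omega_0^c]\le\delta^9$.

\begin{lemma}[Domination of Lie brackets]\label{lem:brackets}
For $t\le4$ we have
\begin{equation}\label{eq:ell}
\E\big[\one_{\Omega_0}(\hat t\,\ell_t)^{10}\big]\le\pp_0 .
\end{equation}
Moreover, for $t\le1$ and $R\ge1$ there is an event $E(t,R)\in\mathcal F_t$ with $\P[E(t,R)^c]\le\pp_0(R^{-10}+\delta)$ on which
\begin{equation}\label{eq:brackets}
\|\cM_t^{-1/2}Z_t^{j,v}\|\le(R/\hat t)^{(1+\|v\|)/2}\qquad\text{for all $j$ and all }|v|<n .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:brackets}]
Define $\hat\cM_t$ and $\hat\ell_t$ like $\cM_t$ and $\ell_t$, with $\hat Z^j_{0,u}$ in place of $Z^j_u$. The entries of $\hat\cM_t$ are polynomials in $S_{0,t}$ involving words of length at most $2n$, with coefficients of total modulus at most $e^{\pp_0}$. Thus $\det\hat\cM_t$ is an increasing polynomial with initial value $\delta^{2d}$. Since $\E|y^v|\le C^{|v|}$, the number $F$ of Theorem~\ref{thm:log} with $q=10$ is at most $\pp_0$. Hence $\E[(t\hat\ell_t)^{10}]\le\pp_0$. On $\Omega_0$ we have $\hat\cM_t\preceq2\cM_t$, and so
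\[
\ell_t\le4\hat\ell_t+2\delta^{-2}\sum_j\|Z^j_t-\hat Z^j_{0,t}\|^2,\qquad\delta^2\ell_t\le1 .
\]
With \eqref{eq:trunc} this proves \eqref{eq:ell}.

Now let $t\le1$, $R_1\ge1$ and $h=\hat t/R_1$. For $t'\in[t,t+h]$ the eigenvalues of $\cM_t^{-1}\cM_{t'}$ are at least one and have product $\exp(\int_t^{t'}\ell)$. Therefore
\[
\|\cM_t^{-1/2}Z^j_{t'}\|^2\le\ell_{t'}\exp\Big(\int_t^{t+h}\ell_u\,du\Big).
\]
By \eqref{eq:ell} and \eqref{eq:trunc}, we have $\|\cM_t^{-1/2}\hat Z^j_{t,t'}\|\le2h^{-1/2}$ outside an event of probability $\pp_0R_1^{-10}+\delta$. Take a union bound over $j$ and over the times $t'=t+\lambda^2h$, where $\lambda$ runs through the nodes of Lemma~\ref{lem:coef} with $b=2n$. Outside an $\mathcal F_t$-event of probability $\pp_0(R_1^{-10}+\delta)$, each of these bounds fails with conditional probability at most $(4b^2+2)^{-1}$.

Given $\mathcal F_t$, the vector $\cM_t^{-1/2}\hat Z^j_{t,t+\lambda^2h}$ has the law of $P(\Delta_\lambda y)$, where $P$ has the coefficients $h^{\|v\|/2}\cM_t^{-1/2}Z_t^{j,v}$. So Lemma~\ref{lem:coef} applies to $\frac12h^{1/2}P$ and gives
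\[
\|\cM_t^{-1/2}Z_t^{j,v}\|\le4\,\pp_0^{\|v\|}h^{-(1+\|v\|)/2}.
\]
This is \eqref{eq:brackets} with $R=\pp_0R_1$. For smaller $R$ we may take $E(t,R)=\emptyset$.
\end{proof}

Let $\bar Z^j_l$ be the mean of $Z^j$ over $I_l$, and put
\[
\Gamma_i=\delta^2I+\sum_{l<i}\sum_j|I_l|\,\bar Z^j_l(\bar Z^j_l)^* .
\]

\begin{lemma}[Polynomially many directions suffice]\label{lem:gram}
With probability at least $0.99$, we have $\cM_t\preceq2\Gamma_i$ for all $i$ and all $t\in I_i$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:gram}]
For $u$ in a cell with left endpoint $t$, put $q_u=\sum_j\|\cM_u^{-1/2}(Z^j_u-Z^j_t)\|^2$. Note that $u-t\le2n\hat t/A$. Take $R=A^{1/4}$. By \eqref{eq:brackets},
\[
\big\|\one_{E(t,R)}\cM_t^{-1/2}(\hat Z^j_{t,u}-Z^j_t)\big\|_2\le(R/\hat t)^{1/2}\sum_{k\ge1}(Cm)^k(2nR/A)^{k/2}\le\pp_0A^{-1/4}\hat t^{-1/2}.
\]
Off $E(t,R)$ we use $q_u\le2\ell_u+2\ell_t$, \eqref{eq:ell} and the Cauchy--Schwarz inequality. With \eqref{eq:trunc} and $\int_0^1du/\hat u\le2n$ we obtain
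\[
\E\Big[\one_{\Omega_0}\int_0^1q_u\,du\Big]\le\pp_0A^{-1/2},\qquad
\E\Big[\one_{\Omega_0}\sum_i\Big(\int_{I_i}\ell_u\,du\Big)^2\Big]\le\pp_0A^{-1}.
\]
For $t\in I_i$ the matrix $\cM_t-\Gamma_i$ is nonnegative. Since the mean minimizes the squared deviation and $\cM$ is increasing,
\[
\operatorname{tr}\big(\cM_t^{-1}(\cM_t-\Gamma_i)\big)\le\int_0^1q_u\,du+\int_{I_i}\ell_u\,du .
\]
If $C_1$ is large, then with probability $0.99$ the right side is at most $\frac12$ for all $i$. The lemma follows.
\end{proof}

\emph{Brownian data} consist of a standard Gaussian $G$ and the drivers
\[
B_k(u)=\big(u,\ h_k^{-1/2}(W_{t_k+h_ku}-W_{t_k})\big).
\]

\begin{lemma}[Brownian data are regular]\label{lem:brownian}
With probability at least $0.9$, Brownian data are moderate and $\Phi_k$ is $(\rho_3,10)$-regular for all $k<N$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:brownian}]
Variation of constants gives $\partial\Phi_k(0)\partial\Phi_k(0)^*=J_{t_k}\Gamma_{i(k)}J_{t_k}^*$. Put $R=(rn)^{-2}$. All events $E(t_k,R)$ occur outside a set of probability $N\pp_0(N^{-2}+\delta)$, which is small. On these events and on $\Omega_0$, Taylor expansion in time and \eqref{eq:brackets} for the words $0\cdots0$ show that
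\[
\big\|\cM_{t_k}^{-1/2}J_{t_k}^{-1}V_j(t_k+\zeta r^2\hat t_k,X_{t_k})\big\|\le(R/\hat t_k)^{1/2}e^{Rr^2}+\delta\le2(R/\hat t_k)^{1/2}
\]
for $|\zeta|\le1$. Here the terms of order $l\ge n$ were bounded by using that the $l$-th Taylor coefficient of $V_j$ in time is at most $(2\eta)^{l+1}$. With Lemma~\ref{lem:gram} we get, with probability at least $0.98$,
\begin{equation}\label{eq:center}
(1-C/n)\det\Gamma_{i(k)}\le\cV_k(0)\le\cW_k(0,\zeta)\le(1+C/n)\det\Gamma_{i(k)}
\end{equation}
for all $k$ and all $|\zeta|\le1$.

For each cell consider the plurisubharmonic function
\[
U_i(z)=\max_{k\colon i(k)=i}\ \max_{|\zeta|\le1}\ \log\cW_k(z,\zeta).
\]
The vector $G$ and the normalized increments of $W$ over the cells form a standard Gaussian vector $x\in\R^{\bar d}$. It is independent of the Brownian bridges on the cells. Given these bridges, $U_i(z)$ is a function of $x+z$. If the data are moderate for some $|x|_\infty\le n$, then by \eqref{eq:apriori} this function is defined and bounded in modulus by $3n^2$ on the polydisc of radius $2n$.

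Apply Lemma~\ref{lem:const} with $R=n$ and $\rho=\bar d\rho_3$. For moderate data it gives $\sup_{|z|_\infty\le\rho_3}U_i(z)\le U_i(0)+2$ for all $i$, outside an event of probability
\[
CAn^4\bar d\,\big(\sqrt{\rho_3}+e^{-n^2/2}\big).
\]
This bound does not involve $N$, and it is below $0.01$ if $C_2$ is large. Since $e^2<10$, the lemma follows from \eqref{eq:center}.
\end{proof}

\section{The probability of success}\label{sec:success}

\begin{proof}[Proof of Proposition~\ref{prop:attempt}(i)]
Couple the attempt with Brownian data which have the same $G$, the same increments $\xi_k$ and independent bridges. Write $\gamma_k=\beta_k[\xi_k]$ and let $\Phi_k$ belong to the Brownian data. We show that $\tilde\Phi_k$ is $\Phi_k$ composed with a map close to the identity.

Let $H_k$ be the event that $B_k$ and $\gamma_k$ have size at most $n^{C_0}$. Let $E_k$ be the event that $|G|_\infty\le2n$, that $H_l$ holds for $l<k$, and that $\Phi_l$ is $(\rho_3,10)$-regular for $l\le k$. The event $E_k$ depends only on the data before step $k$. Put $\rho=\rho_3/200$. On $E_k\cap H_k$ take the $U_j$ from Lemma~\ref{lem:lift} and solve
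\[
d\zeta=\vartheta^2d\gamma^0,\qquad dz'=\sqrt{h_k}\sum_jU_j(\zeta,z)\big(d\gamma^j+\alpha_kz^j_{i(k)}d\gamma^0\big)
\]
from $\zeta=0$, keeping the other coordinates of $z$ fixed. By Lemma~\ref{lem:flow}, the drivers $\gamma=B_k$ and $\gamma=\gamma_k$ define holomorphic maps $\phi_k$ and $\tilde\phi_k$ on $|z|_\infty\le3\rho/4$, both within $\pp\vartheta$ of the identity. The map $\Phi_k$ sends solutions of this equation to solutions of \eqref{eq:step}. In particular, $\Phi_{k+1}=\Phi_k\circ\phi_k$.

By Cauchy's estimates, the map $\epsilon_k=\phi_k^{-1}\circ\tilde\phi_k-\mathrm{id}$ is defined on $|z|_\infty\le\rho/2$. The two drivers have the same increment, so Lemma~\ref{lem:flow} gives
\begin{equation}\label{eq:defect}
\epsilon_k(z)=\sum_{i\ne j}\big(S^{ij}(\gamma_k)-S^{ij}(B_k)\big)b_{k,ij}(z)+O(\pp\vartheta^3).
\end{equation}
Here $\|b_{k,ij}\|\le\pp\vartheta^2$, and $b_{k,ij}$ depends only on the data before step $k$. For $i\ne j$, the variable $\one_{H_k}(S^{ij}(\gamma_k)-S^{ij}(B_k))$ is bounded by $\pp_0$ and is independent of these data. It has mean zero, because a suitable sign change of both drivers preserves their joint law and reverses its sign.

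Let $\chi\colon\C^{\bar d}\to[0,1]$ be $\pp$-Lipschitz, equal to one for $|z|_\infty\le\rho/8$ and zero for $|z|_\infty\ge\rho/4$. Define
\[
\psi_0=\mathrm{id},\qquad\psi_{k+1}=\psi_k+\one_{E_k\cap H_k}\,(\chi\epsilon_k)\circ\psi_k .
\]
For fixed $z$, by \eqref{eq:defect}, the sequence $\psi_k(z)-z$ is a martingale with increments at most $\pp\vartheta^2$, plus a term bounded by $\pp N\vartheta^3\le\pp N^{-1/5}$. Azuma's inequality gives
\[
\P\Big[\max_k|\psi_k(z)-z|_\infty>2N^{-1/10}\Big]\le\pp\exp(-N^{2/5}/\pp).
\]
All $\psi_k$ are Lipschitz with constant $(1+\pp\vartheta^2)^N\le\exp(\pp N^{1/5})$. Take a union bound over a net of $\exp(\pp N^{1/5})$ points in the support of $\chi$. For large $C_3$ we find that $\sup_{k,z}|\psi_k(z)-z|_\infty\le3N^{-1/10}$ with probability at least $0.99$.

Suppose that this holds, that all $E_k\cap H_k$ occur, and that $G$, $\Xi$ and all $\xi_k$ have maximum norm at most $n$. By Lemma~\ref{lem:brownian} this has probability greater than $\frac12$. For $|z|_\infty\le\rho/10$ the cutoff is never active, so $\psi_k$ is holomorphic there. It changes only coordinates which are old at step $k$. Induction therefore gives $\tilde\Phi_k=\Phi_k\circ\psi_k$, since
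\[
\tilde\Phi_{k+1}=\Phi_k\circ\tilde\phi_k\circ\psi_k=\Phi_{k+1}\circ\psi_{k+1}.
\]
For $|z|_\infty\le2\rho_2$, Cauchy's estimates give $\|\partial\psi_k-I\|\le n^{-2}$. So $\cV_k$ and $\cW_k$ for $\tilde\Phi_k$ at $z$ agree, up to a factor $1+O(1/n)$, with those for $\Phi_k$ at $\psi_k(z)$. By $(\rho_3,10)$-regularity and the lower bound in Lemma~\ref{lem:lift}, every ratio examined in a test is at most $40(1+C/n)\le50$. Hence all tests are passed.
\end{proof}

\section{The cost of an attempt}\label{sec:cost}

An attempt needs finitely many values of flows and their derivatives. By \eqref{eq:apriori}, it suffices to know them to $n^C$ binary digits. We use three elementary procedures for bounded holomorphic maps.

First, a value $F(x+iw)$ is obtained from real values by interpolating $u\mapsto F(x+uw)$ at $l$ Chebyshev nodes in $[-1,1]$. If this function is holomorphic for $|u|\le10$, the error at $u=i$ decays geometrically in $l$, and errors in the values are amplified by at most $C^l$.

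Second, derivatives are obtained from difference quotients with exponentially small increments.

Third, consider a differential equation along one straight segment, with parameter $u\in[0,1]$. In our situation its vector field and its Lipschitz constant are small, and the solution is holomorphic for $|u|\le4$. Use Picard iteration, and replace the integrand by its interpolation polynomial at the $l$-th roots of unity. Interpolation followed by integration has norm at most $2$ from the maximum over the nodes to the supremum over the unit disc, by Parseval's identity. So the iteration is a contraction, and $l$ iterations have an error that decays geometrically in $l$.

Each procedure has a cost polynomial in $n$ and in the number of digits, and requires polynomially many digits of its input. They are nested a bounded number of times. An attempt involves at most $n^C$ segments, and each amplifies earlier errors by at most $2$. Consequently, an attempt can be executed with $n^C$ operations from values of the $V_j$ with error at most $2^{-n^C}$. If its data are moderate, which fails with probability at most $\delta^2$, the returned point is computed with error at most $\delta$. Otherwise we return the point $0$.

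\section{Proof of Theorem~\ref{thm:main}}\label{sec:global}

We return to the SDE~\eqref{eq:SDE}. Let
\[
n=\big\lceil(sdmML(1+T)\log(1/\varepsilon))^{C_6}\big\rceil,\qquad b=n^{C_5},\qquad a=(8000Lb^{s-1})^{-1},
\]
where $C_5$ and then $C_6$ are large absolute integers. Put $H=(ca\eta/(mL))^2\ge n^{-Cs}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: the local equation.} Consider a state $(t,x)$ with $T_{i-1}\le t<T_i$, where $T_0=0$, and with $\dist(x,K)<1/(4L)$. Put $H'=\min(H,T_i-t)$. Replace $\mu$ and the $\sigma_j$ by their Taylor polynomials of degree $b-1$ at $x$. By \eqref{eq:gevrey}, the error is at most $L8^{-b}$ on the real ball of radius $1000a$, and the polynomials are bounded by $2L$ on the complex ball of that radius.

Write the SDE with these polynomial coefficients in Stratonovich form, and use $(t+H'u,\,x+aw)$ as time and position. For small $c$, its vector fields $\hat V_0,\dots,\hat V_m$ in the variables $(u,w)$ are holomorphic and bounded by $\eta/10$ for $\|w\|\le500$. For $|u|<1/\eta$, the flow $e^{u\hat V_0}$ moves the ball of radius $2$ by at most $\frac1{10}$. So the pulled-back fields
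\[
V_j(u,w)=\big((e^{u\hat V_0})'(w)\big)^{-1}\hat V_j(e^{u\hat V_0}w)
\]
satisfy the assumptions of Section~\ref{sec:setting}. The map $\Theta_u(w)=x+ae^{u\hat V_0}w$ sends solutions of \eqref{eq:local} to solutions of the polynomial SDE, as long as $\|w\|\le\frac34$.

For large $C_5$, the values of $\mu$ and $\sigma$ at real points approximate the Taylor polynomials well enough to compute the $V_j$ to the accuracy required in Section~\ref{sec:cost}, by the procedures described there. The Taylor coefficients themselves are never formed.

\emph{Step 2: the algorithm.} Start at $(0,x_0)$. From the state $(t,x)$ run an attempt with fresh randomness, and move to $(t+H't_{k_*},\Theta_{t_{k_*}}(\tilde X_{k_*}))$, computed as in Section~\ref{sec:cost}. When the time equals $T_i$, record the position as $Y_i$. Allow at most $Q=\lceil8n(T/H+M)\rceil$ attempts, each with the operation budget of Section~\ref{sec:cost}. Return zero if a budget is exhausted or an operation is undefined. The total cost is at most $n^{Cs}$.

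\emph{Step 3: a supermartingale.} Multiply $\mu$ and $\sigma$ by a $4L$-Lipschitz cutoff which equals one where $\dist(\cdot,K)\le\frac1{2L}$ and zero where $\dist(\cdot,K)\ge\frac3{4L}$. The resulting SDE is globally Lipschitz with constant $5L^2$. Denote its solution from $(t,x)$ by $\bar X^{t,x}$. Put $\chi(x)=\min(1,4L\dist(x,K))$.

Let $f\colon(\R^d)^M\to[0,1]$ be $\varepsilon^{-1}$-Lipschitz for the norm $\max_i\|x_i\|$. Given recorded values $y_1,\dots,y_{i-1}$, define for $t\in[T_{i-1},T_i]$
\[
F(t,x)=\E\Big[\max\Big\{f\big(y_1,\dots,y_{i-1},\bar X^{t,x}_{T_i},\dots,\bar X^{t,x}_{T_M}\big),\ \sup_{u\in[t,T]}\chi(\bar X^{t,x}_u)\Big\}\Big].
\]
Recording $y_i=x$ at time $T_i$ does not change this value. The Markov property gives $\E[F(t',\bar X^{t,x}_{t'})]\le F(t,x)$ for $t\le t'\le T_i$. By Gronwall's inequality, $F$ is Lipschitz in $x$ with constant
\[
C(L+\varepsilon^{-1})e^{CL^4T}\le2^{n/4}.
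\]

Consider an attempt as in Step~1. Put $F_k(w)=F(t+H't_k,\Theta_{t_k}(w))$ for $\|w\|\le1$ and $F_k=1$ elsewhere. A solution of \eqref{eq:local} started in the ball of radius $\frac14$ leaves the ball of radius $\frac34$ within unit time with probability at most $\delta^3$. Until then, its image under $\Theta$ solves an It\^o equation whose coefficients are within $L8^{-b}$ of those of $\bar X$. Gronwall's inequality therefore gives
\[
\mathcal P_{t_k,t_{k+1}}F_{k+1}(w)\le F_k(w)+\delta^2\qquad\text{for }\|w\|\le\tfrac14 .
\]
Summing Proposition~\ref{prop:attempt}(ii) over $k$ and using \eqref{eq:apriori}, we obtain
\[
\E[F_{k_*}(\tilde X_{k_*})]\le\E[F_0(\delta G)]+3N\delta^2 .
\]
The Lipschitz bound controls the initial perturbation $\delta G$ and the error of the computed endpoint. Hence each attempt from a state with $\dist(x,K)<1/(4L)$ raises the conditional mean of $F$ by at most $2^{-n/2}$.

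\emph{Step 4: conclusion.} For the analysis, stop the algorithm when it finishes or when it first reaches a state with $\dist(x,K)\ge1/(4L)$. In the first case $F\ge f(Y)$ by definition. In the second case $F=1\ge f(Y)$, whatever the algorithm does later. At most $T/H+M$ attempts with $k_*=N$ are needed to finish. By Proposition~\ref{prop:attempt}(i) and Hoeffding's inequality, the probability of not stopping within $Q$ attempts is at most $2^{-n}$.

Write $p_K=\P[\exists t\le T\colon X_t\notin K]$. Since $\bar X^{0,x_0}$ and $X$ agree until they leave $K$, we get
\[
\E[f(Y)]\le F(0,x_0)+Q2^{-n/2}+2^{-n}\le\E[f(X_{T_1},\dots,X_{T_M})]+p_K+\varepsilon .
\]
For a closed set $B$ take $f=(1-\dist(\cdot,B)/\varepsilon)^+$. Then
\[
\P[Y\in B]\le\P\big[\dist((X_{T_i})_i,B)\le\varepsilon\big]+p_K+\varepsilon .
\]
By Strassen's theorem \cite[Theorem~11.6.2]{Dudley}, these inequalities imply the existence of a coupling which satisfies \eqref{eq:main}. This proves Theorem~\ref{thm:main}.
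\end{proof}

\chapter{Examples of SDEs}\label{ch:ex}

\section{Setting and assumptions}\label{sec:exsetting}

In Sections~\ref{sec:mom} and~\ref{sec:energy} we assume that $D=\R^d$ and that there are $L_0\ge2$ and $\kappa\ge0$ with
\[
\|\mu^{(i)}(x)\|+\sum_j\|\sigma_j^{(i)}(x)\|\le\big(L_0(1+\|x\|)^\kappa\big)^{i+1}(i!)^s
\]
for all $x$ and $i$. Polynomial coefficients satisfy this condition with $s=1$.

\section{Equations with finite moments}\label{sec:mom}

\begin{cor}[Simulation under a moment bound]\label{cor:moments}
In the setting of Section~\ref{sec:exsetting}, let $1\le p<q$ and $\Lambda\ge1$ satisfy $\|\sup_{t\le T}\|X_t\|\|_q\le\Lambda$. Let $\varepsilon\in(0,1)$ and put $R=\Lambda(6\Lambda/\varepsilon)^{p/(q-p)}$. Then
\[
\big(s\,d\,m\,M\,p\,L_0(2R)^\kappa(1+T)\log(8R/\varepsilon)\big)^{Cs}
\]
operations suffice to produce $Y$ with $\|\max_i\|X_{T_i}-Y_i\|\|_p\le\varepsilon$ under a suitable coupling.
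\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:moments}]
Apply Theorem~\ref{thm:main} to the ball $K$ of radius $R$ with accuracy $\varepsilon'=(\varepsilon/(8R))^p$, and project the outputs onto $K$. Projecting the $X_{T_i}$ changes them by at most $R(\Lambda/R)^{q/p}=\varepsilon/6$ in $L^p$. The projected vectors differ in $L^p$ by at most
\[
\varepsilon'+2R\big(\varepsilon'+(\Lambda/R)^q\big)^{1/p}\le\frac\varepsilon8+\frac\varepsilon4+\frac\varepsilon3 .
\]
The sum of the two errors is less than $\varepsilon$.
\end{proof}

Let $\mathcal L$ be the generator of \eqref{eq:SDE}. If $V\ge\|x\|^q$ and $\mathcal LV\le\lambda V$ on the state space for some $\lambda\ge0$, then the supermartingale inequality gives
\[
\P\Big[\sup_{t\le T}\|X_t\|>R\Big]\le e^{\lambda T}V(x_0)R^{-q}.
\]
Chapter~4 of \cite{HJ} provides such functions, for every $q$, for the stochastic van der Pol and Duffing--van der Pol oscillators, the Lorenz equation with multiplicative noise, the SIR model, the experimental psychology model, the Ginzburg--Landau equation and the Lotka--Volterra systems considered there. On their state spaces all these equations have polynomial coefficients. Each of them can therefore be simulated with $L^p$-error $\varepsilon$ at cost $O(\varepsilon^{-\alpha})$, for all $p\ge1$ and $\alpha>0$.

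Averaging independent samples computes expectations of Lipschitz functions with root mean square error $\varepsilon$ at cost $O(\varepsilon^{-2-\alpha})$. Consider a family of equations with fixed $s$ and $\kappa$, in which $m$, $L_0$ and each moment bound grow polynomially with $d$. Then the implied constant is polynomial in $d$ as well. Point values of the associated Kolmogorov equations are thus computed without the curse of dimensionality and without a monotonicity condition.

\section{Equations with an energy inequality}\label{sec:energy}

\begin{cor}[Simulation under an energy inequality]\label{cor:energy}
In the setting of Section~\ref{sec:exsetting}, assume that
\[
\langle x,\mu(x)\rangle+\tfrac12\sum_j\|\sigma_j(x)\|^2\le L_0(1+\|x\|),\qquad\sum_j\langle x,\sigma_j(x)\rangle^2\le L_0^2(1+\|x\|)^2
\]
for all $x$. Then one can achieve $\P[\max_i\|X_{T_i}-Y_i\|>\varepsilon]\le2\varepsilon$ at a cost which, for fixed $s$ and $\kappa$, is polynomial in $d$, $m$, $M$, $L_0$, $T$, $\|x_0\|$ and $\log(1/\varepsilon)$.
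\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:energy}]
By It\^o's formula, $(1+\|X_t\|^2)^{1/2}$ has drift at most $2L_0$ and volatility at most $2L_0$. Hence $X$ leaves the ball of radius
\[
1+\|x_0\|+2L_0T+2L_0\sqrt{2T\log(1/\varepsilon)}
\]
with probability at most $\varepsilon$. Apply Theorem~\ref{thm:main} to this ball.
\end{proof}

Corollary~\ref{cor:energy} covers the Lorenz--96 model with additive noise on any set of coordinates. It also covers Fourier--Galerkin truncations of the Navier--Stokes and Euler equations on the two- or three-dimensional torus, with additive forcing on any set of modes and with divergence-free Stratonovich transport noise. The cost is polynomial in the number of modes and in the horizon, uniformly over viscosities in $[0,1]$.

\section{Langevin dynamics with a singular potential}

Consider $k$ particles in $\R^3$, with positions $Q$ and momenta $P$, which solve
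\[
dQ=P\,dt,\qquad dP=-(\nabla U(Q)+P)\,dt+\sqrt2\,dW,
\]
where
\[
U(q)=\tfrac12\|q\|^2+\sum_{i<j}\big(\|q_i-q_j\|^{-12}-2\|q_i-q_j\|^{-6}\big).
\]
Let $u(q,p)=(1+k^2+U(q)+\frac12\|p\|^2)^{1/2}$. Along the solution, $u$ has drift at most $3k/2$ and volatility at most $1$. On $K=\{u\le R\}$ all distances between particles are at least $cR^{-1/6}$. The coefficients are rational functions, so Cauchy's estimates give \eqref{eq:gevrey} with $s=1$ and $L=(2kR)^C$. Arguing as for Corollary~\ref{cor:energy}, we find that this Lennard-Jones system can be simulated at a cost polynomial in $k$, $T$, the initial energy and $\log(1/\varepsilon)$.

\backmatter

\end{document}
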